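\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{ass}[prop]{Setting}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\hk}{hyperk\"ahler }
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Lagrangian fibrations and surface decompositions of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Voisin's surface decomposability conjecture for all projective \hk manifolds of dimension at least $20$ that have a nonzero divisor class of square zero, and in particular for all those of Picard number at least five. Nothing is assumed on the deformation type or on the second Betti number. Along the way we show that, from dimension $12$ on, the discriminant of a very general Lagrangian fibration is not a union of hyperplanes, and we bound its weighted degree from below.
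\end{abstract}

\maketitle

\section{Introduction}

Every known deformation class of \hk manifolds was found by starting from a K3 or an abelian surface. Voisin \cite{Voi} conjectured that a trace of this origin is visible on every projective \hk manifold $X$ of dimension $2n$. According to her conjecture, $X$ is \emph{surface decomposable}: it has a generically finite cover in common with a product of $n$ surfaces, and on this cover the symplectic form is a sum of holomorphic two-forms coming from the factors. She verified this for Hilbert schemes, for generalized Kummer varieties and for several explicit families, such as the varieties of lines of cubic fourfolds.

Our main result establishes the conjecture for manifolds whose deformation type is not given in advance.

\begin{thm}\label{main}
Let $X$ be a projective \hk manifold of dimension $2n\ge 20$. If $X$ has a nonzero divisor class of Beauville--Bogomolov square zero, then $X$ is surface decomposable.
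\end{thm}

A subvariety $Z\subset X$ of codimension $i$ is \emph{algebraically coisotropic} if the restriction of the symplectic form to $Z$ is pulled back, by a rational map, from a variety of dimension $2n-2i$. We give the following applications.

\begin{cor}\label{cormain}
Let $n\ge 10$.
\begin{enumerate}
\item Every projective \hk $2n$-fold of Picard number at least five is surface decomposable.
\item The surface decomposable manifolds are dense in every moduli space of polarized \hk $2n$-folds with $b_2\ge5$.
\item A manifold as in Theorem \ref{main} is covered by algebraically coisotropic subvarieties of codimension $i$, for every $1\le i\le n$.
\end{enumerate}
\end{cor}

For O'Grady's sixfolds, Mongardi and Rapagnetta \cite{MR} showed that a divisor of square zero yields a birational Lagrangian fibration, and they determined the polarization type of its fibres. They did so by computing the monodromy group, which reduces the question to one example built from curves on a surface. The fibration is now known to exist for every deformation type \cite{EM,OA1}, and its base is $\PP^n$ \cite{OA2,Liu}. In general, however, there is no example to reduce to, so the surface has to be extracted from the fibration itself. This is the content of the next statement, where \emph{very general} has the meaning fixed in Setting \ref{set}.

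\begin{thm}\label{structure}
Let $f:X\to\PP^n$ be a very general projective Lagrangian fibration with $n\ge10$, and let $(A,\sigma_A)$ be the symplectic abelian scheme of translations of its smooth fibres. There are a smooth projective surface $S$, a holomorphic two-form $\tau_S$ on $S$, and a dominant rational map $\phi:S^n\dashrightarrow A$ such that $\phi^*\sigma_A=\sum_i pr_i^*\tau_S$.
\end{thm}

The closest earlier work is due to Fu, Wang and Zheng \cite{FWZ}, and we follow their strategy. They evaluate at a point $x\in\PP^n$ the sections of $A$ over the lines through $x$. When $n\geq 10$ and $b_2(X)\ge23$, they show by a cup product argument that one of these evaluation maps has a curve as its image, and they assemble the curves into a surface. This leads them to the conclusion that $X$ is of $K3^{[n]}$ type. The evaluation maps, the use of cup products in degree three, and the idea of recovering the surface from the tangent directions of the curves are all theirs. The results we borrow are stated in Theorem \ref{fwz}.

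In \cite{FWZ} the hypothesis $b_2\ge23$ provides a component of the discriminant of degree at least two, which is the starting point of the argument. Our main new ingredient is that such a component always exists.

\begin{thm}\label{disc}
Let $f:X\to\PP^n$ be a very general projective Lagrangian fibration with $n\ge6$. Let $\Delta_i$ be the divisorial components of its discriminant, and let $T_i$ be their local monodromies on the first cohomology of a smooth fibre. Then some $\Delta_i$ is not a hyperplane, and
$$\sum_i \rk(T_i-1)\deg\Delta_i\ \ge\ 5n+b_2(X)-3 .$$
\end{thm}

We also give a direct form of the cup product argument, which does not pass through root systems. We do not obtain the full conjecture. Our method says nothing when there is no divisor of square zero, and it does not determine the deformation type of $X$. The bound $n\geq10$ is imposed by the exceptional reflection and rotation groups of rank at most eight.

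Section \ref{prelim} collects the facts we need on surface decompositions and Lagrangian fibrations. In Section \ref{secdisc} we study the periods of the symplectic form along a hyperplane of the discriminant and prove the first half of Theorem \ref{disc}. In Section \ref{seccurves} we prove the second half and find curves in the fibres. Section \ref{secsurf} contains the construction of the surface and the proofs of the remaining statements.

\section{Preliminaries}\label{prelim}

We work over $\CC$, and $\sigma$ denotes the symplectic form of $X$.

\subsection{Surface decompositions: definition and specialization}

\begin{defn}[\cite{Voi}]
A projective \hk manifold $X$ of dimension $2n$ is \emph{surface decomposable} if there are smooth projective surfaces $S_1,\dots,S_n$, forms $\tau_i\in H^0(S_i,\Omega^2_{S_i})$, a smooth projective variety $\Gamma$, and generically finite surjective morphisms $\varphi:\Gamma\to X$ and $\psi:\Gamma\to\prod_iS_i$, such that
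\begin{equation}\label{dec}
\varphi^*\sigma=\psi^*\Big(\sum_i pr_i^*\tau_i\Big).
\end{equation}
\end{defn}

This property is birational, and it suffices to give $\varphi$ and $\psi$ as rational maps. If $\varphi$ is generically finite and dominant and \eqref{dec} holds, then $\psi$ is automatically generically finite and dominant, because $\sigma^n\neq0$. We will often use that the trace of a holomorphic form under a proper generically finite map of manifolds is holomorphic. Stability under specialization goes back to \cite{Voi}, and we include a proof of the version we need.

\begin{lem}\label{special}
Let $\mathcal X\to C$ be a smooth projective family of \hk manifolds over a smooth connected algebraic curve. If the very general fibre is surface decomposable, so is every fibre.
\end{lem}

\begin{proof}
Fix $0\in C$, a local parameter $t$ and a relative symplectic form $\sigma$ near $0$. We allow finite base changes. By countability of Hilbert schemes, we may assume that $\Gamma,S_i,\varphi,\psi$ are defined over $\CC(C)$. Take the trace of \eqref{dec} under $\psi$ and restrict it to a general slice $S_i\times\{pt\}$. This expresses $\tau_i$ as a rational multiple of the image of $\sigma$ under a correspondence that is generically finite over $S_i$. Hence $\tau_i\wedge dt$ is holomorphic, near $t=0$, on every smooth model of $S_i$ that is proper over $C$.

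In a model of $\Gamma$, choose a component $\Gamma_0$ of the central fibre that dominates $X_0$. After base change it has multiplicity one. The valuation of $\Gamma_0$ restricts to a divisorial valuation on the function field of $S_i$. So, on a suitable model of $S_i$, the divisor $\Gamma_0$ dominates a component $S_{i,0}$ of the central fibre, again of multiplicity one. Since $\tau_i\wedge dt$ is holomorphic, the relative form $\tau_i$ is regular at the generic point of $S_{i,0}$, and it restricts to a rational form $\tau_{i,0}$. Now \eqref{dec} restricts to $\Gamma_0$, so $\Gamma_0\dashrightarrow\prod_iS_{i,0}$ is generically finite. Finally, $\sum pr_i^*\tau_{i,0}$ is a multiple of the trace of a holomorphic form, so each $\tau_{i,0}$ is holomorphic on a smooth projective model of $S_{i,0}$.
\end{proof}

\subsection{Very general Lagrangian fibrations}

A Lagrangian fibration $f:X\to\PP^n$ on a projective \hk manifold deforms along the locus where $f^*\mathcal O(1)$ and a fixed ample class remain algebraic, and the very general member of this family has Picard number two; see \cite{Mat2} and \cite[Lemma 2.1]{FWZ}.

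\begin{ass}\label{set}
Let $f:X\to\PP^n$ be such a very general member, with $n\ge6$. Write $\PP^n=\PP(E)$ for the space of lines in a vector space $E$, and set $m:=n-1$. Let $U\subset\PP^n$ be the locus of smooth fibres, let $A\to U$ be the abelian scheme of translations, and let $\VV:=R^1f_*\QQ|_U$. Let $\Delta=\bigcup\Delta_i$ be the divisorial part of $\PP^n\setminus U$, with local monodromies $T_i$, and set $\kappa:=\sum_i\rk(T_i-1)\deg\Delta_i$.
\end{ass}

By \cite[Corollary 1.2]{KOS}, the general fibre over $\Delta_i$ is reduced of type I, II, III or IV. As recalled in \cite[Lemma 2.2]{FWZ}, it follows that each $T_i$ is of one of two kinds:
\begin{enumerate}
\item[(u)] $T_i$ is unipotent and $\rk(T_i-1)=1$;
\item[(f)] $T_i$ has order $3$, $4$ or $6$ and $\rk(T_i-1)=2$.
\end{enumerate}

\begin{lem}\label{noniso}
The fibration $f$ is not isotrivial.
\end{lem}

\begin{proof}
Otherwise the monodromy group is finite and acts on $H^{1,0}(A_x)$. It is generated by conjugates of the $T_i$. These must be of kind (f), so they act as complex reflections of order at least three. The restriction $H^2(X,\CC)\to H^2(X_x,\CC)$ has rank one \cite{Mat2}. By the global invariant cycle theorem the invariant Hermitian form on $H^{1,0}(A_x)$ is then unique up to scalars, so the action is irreducible. By \cite{ST}, no irreducible finite group of rank $n\ge5$ is generated by complex reflections of order at least three.
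\end{proof}

The form $\sigma$ identifies $A$ with the quotient of $T^*U$ by a Lagrangian lattice. Thus $A$ has a symplectic form $\sigma_A$, and its pullback under the addition $A\times_UA\to A$ is $pr_1^*\sigma_A+pr_2^*\sigma_A$. A local Lagrangian section of $f$ identifies $(X,\sigma)$ with $(A,\sigma_A)$.

\begin{lem}\label{torsor}
There are an integer $d>0$ and a dominant generically finite map $\mu:X\dashrightarrow A$ with $\mu^*\sigma_A=d\cdot\sigma$. In particular $\sigma_A$ is holomorphic on any smooth projective model of $A$.
\end{lem}

\begin{proof}
Take a multisection of degree $d$, with local branches $y_1,\dots,y_d$, and set $\mu(y):=\sum_j(y-y_j(f(y)))$. Then $\mu^*\sigma_A=d\cdot\sigma-f^*\sum_jy_j^*\sigma$. The form $\sum_j y_j^*\sigma$ is a trace, so it is holomorphic on $\PP^n$ and vanishes. The last assertion follows by taking the trace under $\mu$.
\end{proof}

\subsection{Sections over lines}

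For a general line $L\subset\PP^n$, let $j:L\cap U\to L$ be the inclusion. For $x\in\PP^n$, let $\Sigma_x\simeq\PP^m$ be the variety of lines through $x$.

\begin{thm}[Fu--Wang--Zheng]\label{fwz}
In Setting \ref{set} the following hold.
\begin{enumerate}
\item The monodromy of $\VV$ is Zariski dense in $Sp_{2n}$, and $A_x$ is simple for very general $x$.
\item As $L$ varies, $H^1(L,j_*\VV)$ is the sum of a constant local system of rank $b_2(X)-2$ and a local system $\mathbb W$ with fibre $W$ and finite monodromy group $H$. We have $\dim W=\kappa-4n-b_2(X)+2$. If $W\ne0$, it is an absolutely irreducible representation of $H$.
\item Let $\widetilde G\to\Gr(2,E)$ be the normal $H$-cover that trivializes $\mathbb W$, and let $\mathcal D\to\widetilde G$ be the universal line. The general fibre $D_x$ of $\mathcal D\to\PP^n$ is a normal irreducible $H$-cover of $\Sigma_x$. There are an $H$-stable lattice $\Lambda\subset W$ and, over a dense open subset of $U$, morphisms $e_s:\mathcal D\to A$ for $s\in\Lambda$, such that $e_{s+t}=e_s+e_t$ and $e_{gs}(gz)=e_s(z)$ for $g\in H$. For very general $x$ and $s\neq0$, the map $e_s:D_x\to A_x$ is not constant.
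\item For very general $x$ and $s\ne0$ with stabilizer $H_s$, the maps from $D_x$ to $A_x$ and to $\Sigma_x=\PP(T_0^*A_x)$ identify $D_x/H_s$ with the normalization of the projectivized conormal variety of $e_s(D_x)$.
\item Over a dense open subset of $U$, the local system with fibres $IH^3(\Sigma_x,\mathbb W)$ is a direct summand of the sum of $\VV$ and a constant local system.
\end{enumerate}
\end{thm}

In \cite{FWZ}, item (1) is Proposition 2.4, item (2) is Proposition 2.6 with Lemma 2.7, item (3) is Lemmas 3.1--3.3, and items (4) and (5) are Propositions 3.4 and 3.5. They are stated there under the standing assumption $b_2(X)\ge7$. Their proofs use this assumption only to know that $f$ is not isotrivial, and hence has maximal variation by \cite{Bak}. Lemma \ref{noniso} therefore removes it.

\section{The discriminant}\label{secdisc}

The goal of this section is the following statement.

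\begin{prop}\label{nonlinear}
In Setting \ref{set}, the divisor $\Delta$ has a component of degree at least two.
\end{prop}

For a multivalued flat section $\delta$ of the local system with fibres $H_1(X_x,\CC)$, integration of $\sigma$ over $\delta$ gives a closed multivalued holomorphic one-form $\lambda_\delta$ on $U$. It has moderate growth, by regularity of the Gauss--Manin connection. If $\Delta$ were a union of hyperplanes, the leading coefficient of a suitable $\lambda_\delta$ along one of them would have negative degree. We will see that it then has a pole of too high an order at some point.

\begin{lem}\label{leading}
Let $\ell$ be a local equation of $\Delta_i$ at a general point. There are an eigenvector $\delta$ of $T_i$ in the image of $T_i-1$, and a number $0<\gamma\le1$, such that
$$\lambda_\delta=\ell^{\gamma-1}(c\,d\ell+\ell\,\omega),$$
where $\omega$ is a holomorphic one-form and $c$ is a holomorphic function that does not vanish identically on $\Delta_i$. In case (u) we have $\gamma=1$. In case (f) we have $\gamma<1$, and the denominator of $\gamma$ is the order of $T_i$.
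\end{lem}

\begin{proof}
Near a general point of $\Delta_i$, contraction with $\sigma$ identifies $T_{\PP^n}$ with the Hodge subbundle $F^1$ of the Deligne extension of $\VV$ whose residue has eigenvalues in $(-1,0]$; see \cite[\S2]{BS}.

In case (u), choose $\delta'$ with $\delta:=(T_i-1)\delta'\neq0$. Both $\lambda_\delta$ and $\lambda_{\delta'}-\frac{\log\ell}{2\pi i}\lambda_\delta$ are holomorphic. Differentiating the second form shows that $d\ell\wedge\lambda_\delta$ vanishes along $\Delta_i$, so $\lambda_\delta$ has the required shape. The limit of $F^1$ surjects onto the weight two quotient of the limit mixed Hodge structure, on which $\delta$ is nonzero. Hence $c$ is not identically zero on $\Delta_i$.

In case (f), let $\delta_\pm$ be eigenvectors for the two nontrivial eigenvalues. Then $\lambda_{\delta_\pm}=\ell^{\gamma_\pm-1}\omega_\pm$, with $\omega_\pm$ holomorphic and $\gamma_\pm\in(0,1)$ of the stated denominator. The limit of $F^1$ has dimension $n$, and it meets the $T_i$-invariant part in dimension $n-1$. So one of the sections $\omega_\pm$ of $\Omega^1_{\PP^n}$ is nonzero along $\Delta_i$. Since $\lambda_{\delta_\pm}$ is closed, $d\ell\wedge\omega_\pm$ vanishes there.
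\end{proof}

For a nonzero rational function $R=P/Q$ and a point $z$, let $\ord_zR$ be the multiplicity of $P$ at $z$ minus that of $Q$. For a subvariety $Z$, let $\ord_ZR$ be the value at a general point of $Z$.

\begin{lem}\label{poles}
Let $R=P/Q$ be a nonzero rational section of $\mathcal O(-k)$ on $\PP^m$, where $1\le k\le m$ and $Q$ is a product of linear forms. Then $\ord_zR\le-k$ at some point $z$.
\end{lem}

\begin{proof}
Suppose that $Z$ is a linear subspace of codimension $j$ with $-k<\ord_ZR\le-j$. This holds for $Z=\PP^m$. Since $j<k\le m$, we have $\dim Z\ge1$. Choose linear coordinates adapted to $Z$. Take the terms of $P$ and $Q$ of lowest degree in the normal variables, and give these variables general values. We get forms $P_0,Q_0$ on $Z$, where $Q_0$ is a product of linear forms and
$$\deg P_0-\deg Q_0=-k-\ord_ZR<0 .$$
Hence $P_0/Q_0$ has a pole along a hyperplane $Z'\subset Z$. We have $\ord_{Z'}P\le\ord_ZP+\ord_{Z'}P_0$. For $Q$ the corresponding inequality is an equality, as one checks on each linear factor. Thus $\ord_{Z'}R\le\ord_ZR-1$. The lemma follows after at most $k$ steps.
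\end{proof}

\begin{proof}[Proof of Proposition \ref{nonlinear}]
By Theorem \ref{fwz}(1), $\Delta$ is not empty. Suppose that it is a union of hyperplanes. Let $\Pi=\{\ell=0\}$ be one of them, with monodromy $T$, and let $\Pi^\circ\subset\Pi$ be the complement of the others. Take $\delta,\gamma,c$ as in Lemma \ref{leading}. By Hartogs' theorem, the formula of that lemma is valid at every point of $\Pi^\circ$.

The monodromy of a punctured tubular neighbourhood of $\Pi^\circ$ commutes with $T$ and preserves a lattice in the image of $T-1$. It therefore multiplies $\delta$ by units of $\ZZ$, $\ZZ[i]$ or $\ZZ[e^{2\pi i/3}]$. Let $N=2$, $4$ or $6$ be the number of these units, and put $k:=N\gamma$. Then $k$ is an integer with $1\le k\le5\le m$. The leading coefficient $c^N|_\Pi$ of $(c\,\ell^\gamma)^N$ is a single-valued holomorphic section of $\mathcal O(-k)$ on $\Pi^\circ$, and it is rational by moderate growth. Lemma \ref{poles} gives a point $z\in\Pi$ with
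\begin{equation}\label{toobig}
\ord_z(c^N|_\Pi)\le-N\gamma .
\end{equation}

Blow up $z$ in $\PP^n$. Near a general point of the intersection of the exceptional divisor with the strict transform of $\Pi$, choose coordinates $(t,u,w)$, with $w=(w_1,\dots,w_{n-2})$, such that $\ell=tu$ and the exceptional divisor is $\{t=0\}$. As $\Delta$ is a union of hyperplanes, its preimage here is $\{tu=0\}$. Both local monodromies multiply $\delta$ by roots of unity. Hence
$$\lambda_\delta(\partial_u)=t^{\nu}u^{\gamma-1}F(t,u,w)$$
for some $\nu\in\QQ$ and some holomorphic function $F$ not divisible by $t$. Lemma \ref{leading} gives $t^\nu F(t,0,w)=t^\gamma c|_\Pi$, so \eqref{toobig} forces $\nu\le0$. Therefore $\lambda_\delta(\partial_u)$ does not tend to zero as $t\to0$, for general $u$ and $w$.

We now show that it does. Fix a general $w$ and pull $X$ back to the $(t,u)$-plane. After a base change $t=t_1^e$, and near a general value of $u$, the family has a semistable model along $t_1=0$, all of whose strata are smooth over the $u$-disc. The form $\sigma$ pulls back to a holomorphic form on this model. It vanishes on every component of the divisor $\{t_1=0\}$. Indeed, these components map into $f^{-1}(z)$, and every component of that fibre is Lagrangian \cite{Mat1}.

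Locally, $\partial_u$ lifts to a holomorphic vector field that kills $t_1$ and is tangent to these components. The contractions of $\sigma$ with such lifts glue to a relative one-form, because the smooth fibres are Lagrangian. This is a section of the canonical extension of the Hodge bundle, and it vanishes at $t_1=0$. Its periods are thus $O(|t_1\log|t_1||)$. Since $\lambda_\delta(\partial_u)$ is one of them, we have a contradiction.
\end{proof}

\section{Curves in the fibres}\label{seccurves}

In this section we prove the following proposition. Its proof is given in Subsection \ref{proofcurve}.

\begin{prop}\label{curve}
In Setting \ref{set}, assume that $n\ge10$. There is $s\in\Lambda$ such that $e_s(D_x)$ is a curve for general $x$.
\end{prop}

\subsection{The finite monodromy group}

Fix an $H$-invariant scalar product on $W$. A \emph{rotation} is an isometry whose fixed space has codimension two.

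\begin{lem}\label{element}
The group $H$ contains a reflection, or a rotation of order at least three. In particular $W\neq0$.
\end{lem}

\begin{proof}
By Proposition \ref{nonlinear}, there is a line that is simply tangent to a component of $\Delta$ at a general point and transverse to $\Delta$ elsewhere. Let $T$ be the monodromy of that component. A nearby line $L$ contains a disc $\Omega$ that meets $\Delta$ in two points, both with monodromy $T$. A small loop around the divisor of tangent lines acts by the half twist of $\Omega$. If $g$ is the induced automorphism of $H^1(L,j_*\VV)$, the image of $g-1$ therefore lies in the image of $H^1_c(\Omega,j_*\VV)$. On $\Omega$, the local system $\VV$ is the sum of a system of rank two and a constant one, and the latter does not contribute to $H^1_c$.

In case (u), the rank two system is that of an elliptic fibration with two nodal fibres having the same vanishing cycle. Its $H^1_c$ is spanned by the sphere over the segment that joins the two points. This class has nonzero square, and the half twist reverses it.

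In case (f), the rank two system splits over $\CC$ into two systems with monodromies $\zeta$ and $\zeta^{-1}$, of order $3$, $4$ or $6$. Each has a one-dimensional $H^1_c$, which injects into the cohomology of $L$ because $\zeta^2\ne1$. The half twist acts on these two lines by the reduced Burau representation, that is, with eigenvalues $-\zeta$ and $-\zeta^{-1}$. These again have order $3$, $4$ or $6$.

Finally, $g$ has finite order and is trivial on the constant summand. So it acts on $W$ as claimed.
\end{proof}

\begin{lem}\label{group}
There is an orthogonal decomposition $W_\RR=W_1\oplus\dots\oplus W_l$, with $l\geq 1$, whose summands are permuted transitively by $H$, and for which one of the following holds.
\begin{enumerate}
\item[(a)] $\dim W_1\le8$.
\item[(b)] $W_1$ is the standard representation of $\mathfrak S_N$, of dimension $N-1\ge9$, and the stabilizer of $W_1$ in $H$ acts on it through $\{\pm1\}\times\mathfrak S_N$.
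\end{enumerate}
\end{lem}

\begin{proof}
Let $H'$ be the normal subgroup of $H$ generated by the conjugates of the element of Lemma \ref{element}. It has no nonzero invariant vector, since $W_\RR$ is irreducible under $H$. Decompose $W_\RR$ into irreducible $H'$-modules. Each generator acts nontrivially on exactly one summand, because it acts irreducibly on the orthogonal complement of its fixed space. So the summands are pairwise nonisomorphic, and $H$ permutes them. If they have dimension at most eight, we are in case (a).

Otherwise, let $H''$ be the image of $H'$ on one summand. It is an irreducible group of dimension at least nine, generated by reflections or by rotations. By the classification of real reflection groups and by \cite[Theorem 1]{LM}, it is one of the following:
\begin{itemize}
\item a Weyl group of type $A$, $B$ or $D$, or its orientation preserving subgroup;
\item the real group underlying a unitary reflection group of rank at least five that is not the complexification of a real one;
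\item one of the imprimitive groups $G^*$ of \cite{LM}, which extend the imprimitive unitary reflection groups by conjugations of pairs of coordinates.
\end{itemize}
The second case does not occur, since such a group is not generated by complex reflections of order at least three \cite{ST}. In type $A$, the normalizer of $H''$ in the orthogonal group is $\{\pm1\}\times\mathfrak S_N$, and we are in case (b).

In the remaining cases, $H''$ permutes at least five lines or planes through the alternating or the symmetric group. The kernel of this action is the solvable radical of $H''$, and the lines or planes are its isotypic components. They are therefore permuted by the normalizer of $H''$, and refining the decomposition gives case (a). Transitivity always follows from the irreducibility of $W_\RR$.
\end{proof}

\subsection{Cup products}

Fix a very general $x\in U$ and a resolution $R\to D_x$. Let $V:=H^1(A_x,\QQ)$, with the symplectic form $\langle\cdot,\cdot\rangle$ given by a polarization $\theta\in\bigwedge^2V$. We extend scalars without changing the notation. Let $\mathcal R^\bullet$ be the image of $H^\bullet(D_x)$ in $H^\bullet(R)$. It is a ring with an action of $H$. It contains the pullback $h$ of the hyperplane class of $\Sigma_x$, and the classes
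$$a_s:=e_s^*a\quad(a\in V),\qquad \eta_s:=e_s^*\theta .$$
The class $a_s$ is linear in $s$ and $\eta_s$ is quadratic in $s$, so both are defined for $s\in W_\CC$. The map $V\otimes W\to\mathcal R^1$ is nonzero, and it is equivariant for $H$ and for the monodromy in $x$. By Theorem \ref{fwz}(1) and (2), it is injective.

For $a\in V^{1,0}$ we regard $a_s$ as a holomorphic one-form on $R$. Let $k(s)$ be the dimension of the span of these forms in the cotangent space at a general point. If $s\in\Lambda$, then $k(s)=\dim e_s(D_x)$. For real $s$, the class $\eta_s$ is represented by a semipositive form of generic rank $k(s)$. The class $h$ is represented by a semipositive form that is positive on a dense open set. Hence, for real $s\ne0$,
\begin{equation}\label{positivity}
\eta_sh^{m-1}>0,\qquad\qquad \eta_s^2h^{m-2}\ge0,\ \text{ with equality if and only if } k(s)=1 .
\end{equation}
The form $(a,b)\mapsto a_sb_sh^{m-1}$ is monodromy invariant. By \eqref{positivity} it is a nonzero multiple of $\langle a,b\rangle$, with a sign that does not depend on $s$. In particular $h^{m-1}a_s\neq0$ for $a\ne0$.

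The next lemma is a variant of \cite[Lemma 3.6]{FWZ}.

\begin{lem}\label{contraction}
Let $W_1$ be a summand as in Lemma \ref{group}, with stabilizer $H_1$. Let $\Phi:V^{\otimes3}\to\Hom_{H_1}(W_1,\mathcal R^3)$ be a linear map that commutes with the monodromy in $x$. Then there are constants $\lambda_1,\lambda_2,\lambda_3$ such that
$$\Phi(a,b,c)(s)=h\cdot\big(\lambda_1\langle a,b\rangle c_s+\lambda_2\langle b,c\rangle a_s+\lambda_3\langle c,a\rangle b_s\big).$$
\end{lem}

\begin{proof}
As $W_\RR$ is induced from $W_1$, the target of $\Phi$ is $\Hom_H(W,\mathcal R^3)$. The maps from $H^3(D_x)$ to $H^3(R)$ and to $IH^3(D_x)$ have the same kernel, namely the part of weight at most two \cite{Web}. So the target embeds in $\Hom_H(W,IH^3(D_x))=IH^3(\Sigma_x,\mathbb W)$. By Theorem \ref{fwz}(5), it consists of trivial representations and at most one copy of $V$. The nonzero map $a\mapsto(s\mapsto ha_s)$ accounts for that copy. The $Sp(V)$-module $V^{\otimes 3}$ has no trivial summand, and $\Hom_{Sp(V)}(V^{\otimes3},V)$ is spanned by the three contractions. We conclude by Theorem \ref{fwz}(1).
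\end{proof}

For a subspace $W'\subset W_\RR$ with orthonormal basis $s_1,\dots,s_p$, where $p\geq1$, set
$$u_{W'}(a,b):=\sum_{i=1}^pa_{s_i}b_{s_i}\in\mathcal R^2 .$$
This class is skew in $a$ and $b$, and it does not depend on the basis. Since classes of degree one have square zero,
\begin{equation}\label{nilp}
u_{W'}(a,b)^{p+1}=0,\qquad\text{while}\qquad u_{W'}(a,b)\,h^{m-1}\ne0\ \text{ if }\langle a,b\rangle\neq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{disc}]
The first assertion is Proposition \ref{nonlinear}. By Lemma \ref{element}, $W\neq0$. Choose $a,b$ with $\langle a,b\rangle=1$. The class $u_{W_\RR}(a,b)$ is $H$-invariant, so it is a multiple of $h$. By \eqref{nilp} this multiple is nonzero and $h^{\dim W+1}=0$. Hence $\dim W\ge m=n-1$, and Theorem \ref{fwz}(2) gives $\kappa\ge5n+b_2(X)-3$.
\end{proof}

\begin{lem}\label{block}
In the situation of Lemma \ref{group}, suppose that $p:=\dim W_1\le m-1$. Then $k(s)=1$ for every nonzero $s\in W_1$.
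\end{lem}

\begin{proof}
By Lemma \ref{contraction} and skew symmetry, there are constants $\lambda,\lambda'$ such that, for all $s\in W_1$,
\begin{equation}\label{blockeq}
u_{W_1}(a,b)\,c_s=h\cdot\big(\lambda\langle a,b\rangle c_s+\lambda'\langle b,c\rangle a_s+\lambda'\langle c,a\rangle b_s\big).
\end{equation}
Fix $a,b$ with $\langle a,b\rangle=1$ and write $u:=u_{W_1}(a,b)$. Taking $c=a$ gives $ua_s=(\lambda-\lambda')ha_s$, and hence $u^2=(\lambda-\lambda')hu$. Therefore
$$0=u^{p+1}=(\lambda-\lambda')^ph^pu .$$
As $p\le m-1$, it follows from \eqref{nilp} that $\lambda=\lambda'$, and so $u^2=0$. Now take $c\neq0$ orthogonal to $a$ and $b$. Then $0=u^2c_s=\lambda^2h^2c_s$, so $\lambda=\lambda'=0$.

Thus the left side of \eqref{blockeq} vanishes identically. It follows that $(\sum_i\eta_{s_i})\,\eta_s=0$ for every orthonormal basis $s_1,\dots,s_p$ of $W_1$. Choose $s_1$ proportional to $s$ and multiply by $h^{m-2}$. All the terms are nonnegative, so $\eta_s^2h^{m-2}=0$. We conclude by \eqref{positivity}.
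\end{proof}

\begin{lem}\label{symmetric}
In case (b) of Lemma \ref{group}, there is $s\in W_1$ with $k(s)=1$.
\end{lem}

\begin{proof}
Let $\epsilon_1,\dots,\epsilon_N\in W_1$ be the standard vectors permuted by $\mathfrak S_N$, so that $\sum\epsilon_i=0$. Write $a_i:=a_{\epsilon_i}$ and $\eta_i:=\eta_{\epsilon_i}$. For $\sum t_i=0$, the rule $\sum t_i\epsilon_i\mapsto\sum t_i\,a_ib_ic_i$ defines an $H_1$-equivariant map on $W_1$, which is alternating in $a,b,c$. By Lemma \ref{contraction} there is a constant $\lambda$ such that, for $\alpha=\epsilon_i-\epsilon_j$,
\begin{equation}\label{symeq}
a_ib_ic_i-a_jb_jc_j=\lambda h\cdot\big(\langle a,b\rangle c_\alpha+\langle b,c\rangle a_\alpha+\langle c,a\rangle b_\alpha\big).
\end{equation}

Suppose first that $\lambda=0$. Then $a_ib_ic_i$ does not depend on $i$. For every $d\in V$ we have $\sum_id_i=0$, so $\sum_ia_ib_ic_id_i=0$. In particular $\sum_i\eta_i^2=0$, and \eqref{positivity} gives $k(\epsilon_i)=1$.

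Suppose now that $\lambda\ne0$, and fix $i\neq j$. We show that $k(\alpha)=1$. Given independent $a,c\in V^{1,0}$, choose $b$ with $\langle a,b\rangle=1$ and $\langle b,c\rangle=0$. Multiplying \eqref{symeq} by $a_ia_j$ gives $h\,a_ia_jc_\alpha=0$. As $m\ge4$, the class of a nonzero holomorphic three-form is not killed by $h$. Since $a_j=a_i-a_\alpha$, we obtain the pointwise identity
\begin{equation}\label{wedge}
a_i\wedge a_\alpha\wedge c_\alpha=0\qquad\text{for all }a,c\in V^{1,0}.
\end{equation}

If $k(\alpha)\ge3$, then \eqref{wedge} gives $a_i\wedge a_\alpha=0$ for all $a\in V^{1,0}$. At a general point the linear map $a\mapsto a_\alpha$ has rank at least two, so $a_i=\xi a_\alpha$ for a rational function $\xi$ that does not depend on $a$. All these forms are closed, so $d\xi\wedge a_\alpha=0$ for all $a$, and $\xi$ is constant. This contradicts the injectivity of $V\otimes W\to\mathcal R^1$, because $\epsilon_i$ and $\alpha$ are independent.

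If $k(\alpha)=2$, then \eqref{wedge} shows that, at a general point, all the holomorphic forms $a_i$ and $a_j$ lie in the plane spanned by the forms $c_\alpha$. Together with their conjugates they span a space of dimension four, so any product of five of them vanishes. Multiplying \eqref{symeq} by $\eta_\alpha$ then gives $h\eta_\alpha c_\alpha=0$ for all $c\in V$. Hence $h\eta_\alpha^2=0$, which contradicts \eqref{positivity}.
\end{proof}

\subsection{Proof of Proposition \ref{curve}}\label{proofcurve}

Since $n\ge10$, we have $m-1\ge8$. Lemmas \ref{group}, \ref{block} and \ref{symmetric} give $s_0\in W_\RR$ with $k(s_0)=1$. By the Castelnuovo--de Franchis theorem, the $n$-dimensional space of holomorphic forms $a_{s_0}$ is pulled back under a fibration $\pi:R\to C$ onto a curve. As $s_0$ is real, $a_{s_0}\in\pi^*H^1(C)$ for every $a\in V$.

The conditions $a_s\in\pi^*H^1(C)$, for $a\in V$, are linear in $s$ and defined over $\QQ$. They have a nonzero real solution, so they have a nonzero solution $s\in\Lambda$. For this $s$ the image $e_s(D_x)$ is a curve. Since $x$ is very general and $\Lambda$ is countable, the same holds for general $x$.\qed

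\section{Surface decompositions and applications}\label{secsurf}

Let $n\ge10$, let $s$ be as in Proposition \ref{curve}, and let $G_s$ be a resolution of $\widetilde G/H_s$. The map $e_s$ descends to a rational map $e:\mathcal D_s\dashrightarrow A$ on the universal line $\mathcal D_s\to G_s$. By Lemma \ref{torsor}, the form $e^*\sigma_A$ is holomorphic on this $\PP^1$-bundle. It is therefore the pullback of a closed holomorphic two-form $\tau$ on $G_s$. The surface we are looking for is the space of leaves of $\ker\tau$; compare \cite[Section 5]{FWZ}.

\begin{lem}\label{leaves}
There are a smooth projective surface $S$, a form $\tau_S\in H^0(S,\Omega_S^2)$, and a generically finite map $p\mapsto K_p$ from $S$ to the space of hyperplanes of $E$, with the following property. If $I:=\{(p,x):x\in\PP(K_p)\}\subset S\times\PP^n$, then $e$ factors through a rational map $\bar e:I\dashrightarrow A$ over $\PP^n$, and $\bar e^*\sigma_A=pr_S^*\tau_S$.
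\end{lem}

\begin{proof}
Let $z\in G_s$ be a general point, lying over the line $\PP(M)$, so that $T_zG_s=M^*\otimes E/M$. For general $x\in\PP(M)$, the subspace $x^\perp\otimes E/M$ is the tangent space of $D_x/H_s$. It is isotropic for $\tau$, because $A_x$ is Lagrangian. Hence $\tau_z$ has no component in $\Sym^2M\otimes\bigwedge^2(E/M)^*$, and it is given by a quadratic form:
$$\tau_z\in\textstyle\bigwedge^2M\otimes\Sym^2(E/M)^*.$$
The form $\sigma_A$ pairs the tangent space of $A_x$ perfectly with $T_x\PP^n$, and $\mathcal D_s\to\PP^n$ is submersive at $(z,x)$. So a vector in $x^\perp\otimes E/M$ is killed by $de$ if and only if it lies in $\ker\tau_z$. Since $e_s(D_x)$ is a curve, the quadratic form has rank one. Let $K/M$ be its kernel, where $K=K_z$ is a hyperplane of $E$. Then $\ker\tau_z=M^*\otimes K/M$, which has dimension $2n-4$. As $\tau$ is closed, these subspaces form a foliation.

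We claim that $K$ is constant along a leaf. On the leaf choose a local frame $v_1,v_2$ of $M$ and a local equation $\chi\in E^*$ of $K$. Then $\chi(v_i)=0$ and $\chi(dv_i)=0$. Differentiating, we get
$$d\chi(v_i)=0,\qquad d\chi\wedge dv_i=0\qquad(i=1,2).$$
The components of $dv_1$ and $dv_2$ in $K/M$ together form a coframe of the leaf. By Cartan's lemma, the components of $d\chi|_K$ lie in the span of those of $dv_1$, and also in the span of those of $dv_2$. So $d\chi|_K=0$, as claimed.

The general fibres of $z\mapsto K_z$ have dimension at most $\dim\Gr(2,K)=2n-4$. Their components are therefore the closures of the leaves. The Stein factorization gives a dominant map $G_s\dashrightarrow S$ onto a smooth projective surface, and after blowing up we may assume that $p\mapsto K_p$ is a morphism. The form $\tau$ is closed and its kernel is tangent to the fibres. So it is the pullback of a form $\tau_S$, which is holomorphic because $\tau$ is.

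Let $F\to\Gr(2,K)$ be the normal finite cover birational to a very general fibre of $G_s\dashrightarrow S$. For very general $x\in\PP(K)$, let $\Sigma'\simeq\PP^{n-2}$ be the variety of lines through $x$ in $\PP(K)$. The preimage of $\Sigma'$ in $F$ is normal by Kleiman's transversality theorem, and each of its components is contracted by $e$. By Theorem \ref{fwz}(4), each component is birational to a general fibre of the projectivized conormal variety of the curve $e_s(D_x)$. Such a fibre maps isomorphically onto a hyperplane of $\Sigma_x$. So the cover splits completely over $\Sigma'$. Every effective divisor of $\Gr(2,K)$ meets $\Sigma'$, so the cover is unramified, and hence $F=\Gr(2,K)$.

It follows that the general fibre of $\mathcal D_s\dashrightarrow I$ is a single copy of $\Sigma'$, which $e$ contracts. This gives $\bar e$. The equality of forms holds because it holds after pullback to $\mathcal D_s$.
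\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
The general fibre $I_x$ of $I\to\PP^n$ is an irreducible curve, since it is dominated by $D_x$. Let $J$ be the component of the $n$-fold fibre product $I\times_{\PP^n}\dots\times_{\PP^n}I$ that dominates $\PP^n$. It has dimension $2n$. Define
$$\phi:J\dashrightarrow A,\qquad\phi(p_1,\dots,p_n,x):=\sum_i\bar e(p_i,x).$$
By Lemma \ref{leaves} and the additivity of $\sigma_A$, we have $\phi^*\sigma_A=\sum_ipr_i^*\tau_S$. For very general $x$, the curve $\bar e(I_x)$ lies in a simple abelian variety of dimension $n$, so its $n$-fold sum is all of $A_x$. Thus $\phi$ is dominant, and $\phi^*\sigma_A$ is generically nondegenerate. The projection $J\to S^n$ is then generically finite. The points $x$ lying over a given $(p_1,\dots,p_n)$ in the fibre product form a linear space, so this projection is birational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
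Up to sign and reflections in prime exceptional divisors, the given isotropic class lies in the closure of the movable cone \cite[Section 6]{Mar}; this is the reduction used in \cite{MR}. By \cite{MZ} the class is then nef on a birational \hk model of $X$, and we may replace $X$ by that model. By \cite[Theorem 1.2]{EM} or \cite{OA1}, a multiple of the class defines a Lagrangian fibration, whose base is $\PP^n$ by \cite{OA2,Liu}.

Deform $X$ keeping this class and an ample class algebraic, and join $X$ by an algebraic curve to a very general member of the family. The very general fibre $X'$ over this curve is as in Setting \ref{set}. Lemma \ref{torsor} and Theorem \ref{structure} give dominant generically finite maps
$$X'\overset{\mu}{\dashrightarrow}A\overset{\phi}{\dashleftarrow}S^n .$$
On a dominant component of their fibre product, the pullbacks of $\sigma$ and of $\frac1d\sum_ipr_i^*\tau_S$ agree. So $X'$ is surface decomposable, and by Lemma \ref{special} so is $X$.
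\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
(1) An indefinite lattice of rank at least five has a nonzero isotropic vector, by Meyer's theorem.

(2) For the same reason $H^2(X,\QQ)$ is isotropic, so its rational isotropic lines are dense among the real ones. Let $\omega$ be the polarization, and choose a nonzero real isotropic class $l$ of type $(1,1)$. The plane spanned by $\omega$ and $l$ is nondegenerate. If $l'$ is a rational isotropic class close to $l$, there is therefore a period orthogonal to $\omega$ and $l'$ close to that of $X$. We conclude by the local Torelli theorem and Theorem \ref{main}.

(3) This consequence of surface decomposability was observed in \cite{Voi}. With the notation of \eqref{dec}, let $y\in\Gamma$ be general. For $j\le i$, choose a curve $C_j\subset S_j$ through $pr_j(\psi(y))$. Let $Z$ be the component through $y$ of
$$\psi^{-1}(C_1\times\dots\times C_i\times S_{i+1}\times\dots\times S_n).$$
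On $Z$, the form $\varphi^*\sigma$ is the pullback of a generically nondegenerate form on $S_{i+1}\times\dots\times S_n$. So the kernel of $\sigma$ on $\varphi(Z)$ is a foliation with algebraic leaves of dimension $i$. As $\sigma$ is closed, it descends to the space of leaves. Hence $\varphi(Z)$ is an algebraically coisotropic subvariety of codimension $i$ through the general point $\varphi(y)$.
\end{proof}

\end{document}
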